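\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\one{\mathbf 1}
\def\XX{\boldsymbol X}
\def\negl{O(\eps^\infty)}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Integral curves of two-dimensional Euler flows]{The sharp threshold for almost everywhere uniqueness of integral curves of two-dimensional Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finite enstrophy is the exact threshold, on the Lebesgue scale, for almost everywhere uniqueness of particle trajectories in a two-dimensional ideal fluid. For $1<p<2$ and a Baire generic initial vorticity in $L^p(\T^2)$, the unforced Euler equations have a unique admissible solution, which conserves energy and is the vanishing viscosity limit. We prove that its integral curves starting at $\mathscr L^2$-a.e.\ point are dense among all continuous paths starting at that point. In contrast, we prove that every weak solution with vorticity in $L^\infty_tL^2_x$ has exactly one integral curve starting at $\mathscr L^2$-a.e.\ point. The first result combines a convex integration scheme for the density alone with a stability estimate for small vortex dipoles. The second uses the transport of vorticity to reach an endpoint that the theory of general Sobolev fields does not cover.
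\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Euler equations, Sobolev vector fields, integral curves, continuity equation, vortex dipoles.

\medskip\noindent{\sc MSC (2020): 35Q31 - 35A02 - 35Q49 - 34A12 - 76B47.}

\section{Introduction}

This paper concerns the motion of particles in solutions of the incompressible Euler equations
\begin{equation}\label{eq_euler}
\begin{cases}
\partial_tu+\diver(u\otimes u)+\nabla \mathsf p=0,\qquad \diver u=0,\\
u(0,\cdot)=K*\omega_0
\end{cases}
\end{equation}
on $[0,1]\times\T^2$. Here $K$ is the Biot--Savart kernel, and $\omega_0$ belongs to the space $L^p_0$ of functions in $L^p(\T^2)$ with zero mean. We write $\omega=\curl u$, so that $u=K*\omega$. A distributional solution is \emph{admissible} if it is weakly continuous in $L^2$ and $\|u(t)\|_{L^2}\le\|u(0)\|_{L^2}$ for all $t$. We also consider nonnegative distributional solutions, with $\rho$ and $\rho u$ integrable, of
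\begin{equation}\label{eq_continuity}
\partial_t\rho+\diver(\rho u)=0 .
\end{equation}

Smooth data give global smooth solutions of \eqref{eq_euler}. For bounded $\omega_0$, Yudovich \cite{Y} showed that there is a unique solution with bounded vorticity. Its velocity has a unique flow, made of area-preserving homeomorphisms, which transports $\omega$. For $\omega_0\in L^p_0$ with $1<p<\infty$, the velocity is only in $W^{1,p}$, and two notions of particle motion must be distinguished. We state them in dimension $d$.

\begin{definition}
An \emph{integral curve} of a Borel field $u:(0,1)\times\T^d\to\R^d$ is an absolutely continuous path $\gamma:[0,1]\to\T^d$ whose derivative equals $u(t,\gamma(t))$ at almost every time. It \emph{starts} at $\gamma(0)$.
\end{definition}

\begin{definition}
A \emph{regular Lagrangian flow} of $u$ is a Borel map $\XX:[0,1]\times\T^d\to\T^d$ which assigns to $\mathscr L^d$-a.e.\ $x$ an integral curve $\XX(\cdot,x)$ starting at $x$, in such a way that the measures $\XX(t,\cdot)_\#\mathscr L^d$ have uniformly bounded densities.
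\end{definition}

By the theory of DiPerna and Lions \cite{DL}, a divergence-free field in $L^1_tW^{1,p}_x$ has a unique regular Lagrangian flow, and this flow preserves $\mathscr L^d$. Whether other integral curves start from a set of positive measure depends on $p$. They do not if $p>d$ (Caravenna and Crippa \cite{CC}), or if $\nabla u\in L^1_tL^{d,1}_x$ (Bru\`e, Colombo and De Lellis \cite{BCD}). For $p<d$, a counterexample was found in \cite{BCD}, building on the convex integration method of \cite{MSz,MSa}. Pitcho and Sorella \cite{PS} then obtained any prescribed finite number of integral curves from almost every point, and Kumar \cite{Ku} obtained almost everywhere non-uniqueness for a continuous field. The sharp range of exponents for uniqueness in \eqref{eq_continuity} is now known as well \cite{BCK1,CS,H}.

The fields in these counterexamples are designed for the purpose, which leaves open whether the phenomenon occurs in a fluid. For the three-dimensional Navier--Stokes equations it does not: almost everywhere uniqueness was proved by Robinson and Sadowski \cite{RS} for suitable weak solutions and by Galeati \cite{G} for Leray solutions. For the Euler equations, L\"u, R\"ockner and Zhu \cite{LRZ} found weak solutions with non-unique trajectories. In their work the velocity is itself a product of convex integration.

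We show that, below finite enstrophy, non-uniqueness is the typical behaviour of the solution determined by the Cauchy problem. Moreover, the differential equation for the particles then puts no constraint on the shape of their paths.

\begin{theorem}\label{t_main}
Let $p\in(1,2)$. There is a dense $G_\delta$ set $\mathcal G\subset L^p_0$ such that the following holds for every $\omega_0\in\mathcal G$.
\begin{itemize}
\item[(U)] Problem \eqref{eq_euler} has exactly one admissible solution $u$. It belongs to $C([0,1];W^{1,p})$, its energy is constant, and its vorticity is transported by its regular Lagrangian flow. It is the limit in $C([0,1];L^2)$, as the viscosity vanishes, of the Leray solutions of the Navier--Stokes equations with the same datum.
\item[(NU)] Let $v$ be any Borel map equal to $u$ almost everywhere. For $\mathscr L^2$-a.e.\ $x$, the integral curves of $v$ starting at $x$ are dense, for the uniform distance, in $\{\gamma\in C([0,1];\T^2):\gamma(0)=x\}$.
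\end{itemize}
\end{theorem}

Property (U) follows from a category argument which goes back to Lions \cite[Chapter 4]{L}. The new statement is (NU). Our second result shows that the range of $p$ cannot be enlarged, even to its endpoint.

\begin{theorem}\label{t_two}
Let $u$ be a weak solution of \eqref{eq_euler} with $\omega\in L^\infty((0,1);L^2(\T^2))$. Let $v$ be any Borel map such that $v(t,x)=\int_{\T^2}K(x-y)\omega(t,y)\,dy$ whenever this integral converges absolutely. Then for $\mathscr L^2$-a.e.\ $x$ exactly one integral curve of $v$ starts at $x$.
\end{theorem}

Some condition on the representative is needed here: if a smooth shear flow is redefined as zero on a transversal line, particles may stop on that line. The proof uses the Euler dynamics in an essential way. For general fields, the uniqueness results quoted above require $\nabla u\in L^{2,1}$, and according to \cite[Remark 1.2]{CS} uniqueness of integrable solutions of \eqref{eq_continuity} can fail when $\nabla u\in L^\infty_tL^2_x$.

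As in \cite{BCD,PS}, we deduce (NU) from a statement on positive densities by means of Ambrosio's superposition principle. It says that the single field $u$ can imitate the action of every smooth field, compressible or not.

\begin{theorem}\label{t_density}
The set $\mathcal G$ can be chosen so that the following also holds for the solution $u$ in \emph{(U)}. Let $\bar\rho\ge0$ and $\bar b$ be smooth on $[0,1]\times\T^2$, with $\partial_t\bar\rho+\diver(\bar\rho\,\bar b)=0$, and let $\eta>0$. Then \eqref{eq_continuity} has a nonnegative solution $\rho\in C([0,1];L^1(\T^2))$ such that
\begin{itemize}
\item[(i)] $\rho(0)=\bar\rho(0)$ and $\rho(1)=\bar\rho(1)$,
\item[(ii)] $\sup_t\|\rho(t)-\bar\rho(t)\|_{L^1}\le\eta$,
\item[(iii)] $\rho(t)$ vanishes a.e.\ on $\{\bar\rho(t)=0\}$ for every $t$.
\end{itemize}
\end{theorem}

The proofs rest on three ideas. First, we decouple the density from the velocity. The schemes of \cite{MSa,BCD,PS} add small travelling blobs to both unknowns. We isolate a $G_\delta$ property of the velocity, the presence of \emph{carriers}, under which the iteration runs on the density alone.

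Second, we produce carriers with exact Euler solutions, by sending a small vortex dipole through a given smooth flow. Travelling dipoles were used as approximate building blocks for convex integration in \cite{BCK2}, but here no error is allowed. As $p$ approaches $2$, the distance travelled by the dipole, measured in its own widths, must be an arbitrarily large power of the ratio between its width and its core radius. The background flow also breaks the reflection symmetry of the dipole. We handle this with an expansion to all orders and a modulated relative energy. Expansions combined with Arnold-type energies appear in \cite{DDMW} for separated vortices and in \cite{DG} for a symmetric viscous dipole. The coercivity that we use is that of the circular patch \cite{WP,T}.

Third, for Theorem \ref{t_two} we observe that a cluster of vorticity, weighted by $|\omega|^{4/3}$, cannot propel itself faster than a multiple of $\|\omega\|_{L^2}$. A two-sided version of the rising sun lemma turns this into a bound on the displacement of every particle. We apply this bound around a regular trajectory, using maximal functions as in \cite{CDL,CC}.

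The velocities that we construct are unbounded. We do not know whether almost everywhere uniqueness can fail for a continuous Euler flow whose vorticity lies in $L^p$, $1<p<2$, and is transported.

\section{Preliminary lemmas}

We identify functions on $\T^2=\R^2/\mathbb Z^2$ with periodic functions, and we lift curves and small sets to $\R^2$. Put $x^\perp=(-x_2,x_1)$. Let $G$ be the zero-mean solution of $\Delta G=\delta_0-1$. Then $K=\nabla^\perp G$ is odd, and $G-\frac1{2\pi}\log|x|$ is smooth near $0$. The planar kernel is $K_0(x)=x^\perp/(2\pi|x|^2)$.

\subsection{Antidivergences}

\begin{lemma}\label{l_antidiv}
Let $f,g$ be probability densities supported in a ball of radius $\varrho$. There is a field $\mathcal R(f,g)\in L^1$, supported in the same ball, with $\diver\mathcal R(f,g)=f-g$ and $\|\mathcal R(f,g)\|_{L^1}\le2\varrho$.
\end{lemma}

\begin{proof}
Define it on test fields $\Phi$ by
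\[
\int\mathcal R(f,g)\cdot\Phi=\int_0^1\!\!\iint\Phi(x+s(x'-x))\cdot(x'-x)f(x)g(x')\,dx\,dx'\,ds .
\]
This is an absolutely continuous measure with the stated support and mass. Taking $\Phi$ to be a gradient gives its divergence.
\end{proof}

\subsection{Stability of smooth solutions}

Let $\omega^*$ and $\omega$ be the vorticities of two smooth solutions. Their difference $w=\omega-\omega^*$ solves $\partial_tw+u\cdot\nabla w=-(K*w)\cdot\nabla\omega^*$. Since $K\in L^1$, Gr\"onwall's lemma gives
\begin{equation}\label{eq_Lpstab}
\|\omega(t)-\omega^*(t)\|_{L^p}\le C(\omega^*)\|\omega(t')-\omega^*(t')\|_{L^p}\qquad\text{for }t,t'\in[0,1].
\end{equation}
We also use the classical relative energy inequality (see \cite[Chapter 4]{L}). If $u^*$ is a smooth Euler solution, and $u$ is an admissible Euler solution ($\nu=0$) or a Leray solution with viscosity $\nu\le1$, then
\begin{equation}\label{eq_weakstrong}
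\sup_t\|u(t)-u^*(t)\|^2_{L^2}\le C(u^*)\big(\|u(0)-u^*(0)\|_{L^2}^2+\nu\big).
\end{equation}

\begin{lemma}\label{l_generic}
Let $p\in(1,2)$. There is a $G_\delta$ set $\mathcal G_0\subset L^p_0$, containing all smooth data, on which \emph{(U)} holds. The solution map $\mathcal G_0\to C([0,1];L^2)$ is continuous.
\end{lemma}

\begin{proof}
Let $\mathcal S_\sigma(\omega_0)$ consist of the admissible Euler solutions, and the Leray solutions with viscosity less than $\sigma$, whose initial vorticity is at $L^p$ distance less than $\sigma$ from $\omega_0$. Let $D(\omega_0)$ be the infimum over $\sigma>0$ of the diameter of this set for the norm $\sup_t\|\cdot\|_{L^2}$. The sets $\{D<1/n\}$ are open. By \eqref{eq_weakstrong} and $W^{1,p}\subset L^2$, the function $D$ vanishes at smooth data. Put $\mathcal G_0=\{D=0\}$.

If $\omega_0\in\mathcal G_0$ and smooth data converge to $\omega_0$ in $L^p$, the corresponding velocities form a Cauchy sequence in $C([0,1];L^2)$, bounded in $L^\infty_tW^{1,p}_x$. Their limit is a solution with constant energy. By the stability theorem of \cite{DL}, the vorticities converge in $C([0,1];L^p)$ to the function obtained by transporting $\omega_0$ with the regular Lagrangian flow of the limit. Uniqueness, continuity and the vanishing viscosity limit all follow from $D(\omega_0)=0$.
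\end{proof}

\subsection{Building blocks}

A carrier is a small ball which travels along a prescribed segment at nearly the velocity of the fluid.

\begin{definition}\label{d_carrier}
Let $u\in L^1((0,1)\times\T^2;\R^2)$, let $J\subset(0,1)$ be an open interval, $x_0,z\in\R^2$ and $\eta>0$. A \emph{$(J,x_0,z,\eta)$-carrier} of $u$ consists of a radius $\varrho>0$ and a curve $Y\in C^1([t_0,t_1];\R^2)$, where $t_0<t_1$ belong to $J$, such that
\[
\varrho+|Y(t_0)-x_0|+\int_{t_0}^{t_1}\Big|\dot Y-\frac z{t_1-t_0}\Big|\,dt+\int_{t_0}^{t_1}\!\fint_{B_\varrho(Y(t))}|u(t,x)-\dot Y(t)|\,dx\,dt<\eta .
\]
We say that $u$ \emph{has all carriers} if one exists for every $(J,x_0,z,\eta)$.
\end{definition}

For fixed $(J,x_0,z,\eta)$, having a carrier is an open condition on $u\in L^1$. To have all carriers, it is enough to have those with rational data and $z\ne0$. The next proposition, proved in Section \ref{s_dipole}, is our source of carriers.

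\begin{prop}\label{p_dipole}
Let $p\in(1,2)$ and let $\bar u=K*\bar\omega$ be a smooth Euler solution on $[t_0,t_1]$. Suppose that
\begin{equation}\label{eq_ode}
\frac{d\bar X}{dt}=\bar u(t,\bar X)-\frac{\bar\xi^\perp}{|\bar\xi|^2},\qquad \frac{d\bar\xi}{dt}=(\bar\xi\cdot\nabla)\bar u(t,\bar X),
\end{equation}
with $\bar\xi(t)\ne0$ and $\bar X(t)\notin\supp\bar\omega(t)$ for all $t\in[t_0,t_1]$. Then there are Euler solutions $u^\eps=K*\omega^\eps$ on $[t_0,t_1]$ with bounded vorticity, smooth curves $Y^\eps$ and radii $r_\eps>0$ such that, as $\eps\to0$,
\[
\|\omega^\eps(t_0)-\bar\omega(t_0)\|_{L^p}+r_\eps+\|Y^\eps-\bar X\|_{C^1}+\sup_t\sup_{B_{r_\eps}(Y^\eps(t))}|u^\eps(t,\cdot)-\dot Y^\eps(t)|\longrightarrow0 .
\]
\end{prop}

\section{Iteration scheme}

In this section $u$ is a fixed field which has all carriers, $\bar\rho\ge0$ is smooth, and $\mathcal U=\{\bar\rho>0\}\cap\{0<t<1\}$. Following \cite{MSz}, we work with solutions of
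\begin{equation}\label{eq_defect}
\partial_t\rho_q+\diver(\rho_qu)=-\diver R_q .
\end{equation}
The field $u$ does not depend on $q$. One step of the iteration is the following.

\begin{prop}\label{p_inductive}
Let $R\in L^1((0,1)\times\T^2;\R^2)$ vanish outside $\mathcal U$, and let $\eta>0$. There are a bounded $\theta\in C([0,1];L^1)$ with compact support in $\mathcal U$ and a field $R'\in L^1$ vanishing outside $\mathcal U$ such that $\partial_t\theta+\diver(\theta u)=\diver(R-R')$ and
\begin{itemize}
\item[(a)] $\|R'\|_{L^1}\le\eta$ and $\sup_t\|\theta(t)\|_{L^1}\le\eta$,
\item[(b)] $\|\theta u\|_{L^1}\le\|R\|_{L^1}+\eta$,
\item[(c)] $\theta\ge-\eta\bar\rho$.
\end{itemize}
\end{prop}

We can approximate $R$ in $L^1$ by a finite sum of constant fields on disjoint compact boxes in $\mathcal U$, put the difference into $R'$, and treat each box separately. It is therefore enough to prove the proposition for $R=c\,\one_{I\times B}$, where $c\in\R^2\setminus\{0\}$, $B$ is a square, and $I\times B\subset\mathcal U$ is compact.

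\subsection{Choice of the parameters}

For $\ell>0$ put $z=\ell c/|c|$ and $R_\ell(t,x)=\int_0^1R(t,x-sz)\,ds$. Then
\begin{equation}\label{eq_divRl}
\diver R_\ell=\ell^{-1}|c|\,\one_I(\one_B-\one_{B+z}).
\end{equation}
Fix $\ell$ so small that $\|R-R_\ell\|_{L^1}\le\eta/3$ and that the compact set $\mathcal K=I\times\{\dist(\cdot,B)\le2\ell\}$ lies in $\mathcal U$. Next fix $\sigma\in(0,1/2)$ with $9\sigma\|R\|_{L^1}\le\eta/3$. A large integer $n$ will be chosen last.

\subsection{Definition of the perturbation}

Divide $B$ into equal squares $Q$ of diameter at most $\sigma\ell$, with centres $x_Q$, and divide $I$ into $n$ equal intervals $J$. Put $m=|c||J||Q|/\ell$ and $\varphi_Q=\one_Q/|Q|$. The sum of $m$ over all pairs $(J,Q)$ is $\|R\|_{L^1}/\ell$.

For each pair choose a $(J,x_Q,z,\sigma\ell)$-carrier, defined on $[t_0,t_1]$, and let $\Theta(t,\cdot)$ be the uniform probability density on $B_\varrho(Y(t))$. Then
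\begin{equation}\label{eq_Theta}
\partial_t\Theta+\diver(\dot Y\Theta)=0,\qquad \supp\Theta(t)\subset B_{\sigma\ell}\Big(x_Q+\frac{t-t_0}{t_1-t_0}z\Big).
\end{equation}
Let $\chi_0,\chi_1,\chi_2$ be the continuous functions of time which increase linearly from $0$ to $1$ on
\[
J,\qquad[t_0,t_0+\sigma(t_1-t_0)],\qquad[t_1-\sigma(t_1-t_0),t_1]
\]
respectively, and are locally constant elsewhere. We omit the dependence of these objects on $(J,Q)$. Set $\theta=\theta^{(p)}+\theta^{(c)}$, where
\[
\theta^{(p)}=\sum_{J,Q}m(\chi_1-\chi_2)\Theta,\qquad
\theta^{(c)}=\sum_{J,Q}m\big[(\chi_0-\chi_1)\varphi_Q-(\chi_0-\chi_2)\varphi_{Q+z}\big].
\]
Both terms are bounded, continuous in time with values in $L^1$, and supported in $\mathcal K$.

\subsection{Definition of the new error}

We compute
\[
\partial_t\theta=\sum_{J,Q}m\big[(\chi_1-\chi_2)\partial_t\Theta+\dot\chi_1(\Theta-\varphi_Q)-\dot\chi_2(\Theta-\varphi_{Q+z})+\dot\chi_0(\varphi_Q-\varphi_{Q+z})\big].
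\]
By \eqref{eq_divRl}, the terms containing $\dot\chi_0$ add up to $\diver R_\ell$. The required equation thus holds with $R'=R-R_\ell-\theta^{(c)}u-R^{carr}$, where
\[
R^{carr}=\sum_{J,Q}m\big[(\chi_1-\chi_2)(u-\dot Y)\Theta+\dot\chi_1\mathcal R(\Theta,\varphi_Q)-\dot\chi_2\mathcal R(\Theta,\varphi_{Q+z})\big].
\]

\subsection{Estimates}

By \eqref{eq_Theta}, when $\dot\chi_1\neq0$ both $\Theta$ and $\varphi_Q$ are supported in $B_{2\sigma\ell}(x_Q)$. The same holds for $\dot\chi_2$, with $Q+z$ in place of $Q$. Hence $R'$ is supported in $\mathcal K$. Lemma \ref{l_antidiv} and Definition \ref{d_carrier} give
\[
\|R^{carr}\|_{L^1}\le\sum_{J,Q}m\,(1+4+4)\sigma\ell\le\frac\eta3,\qquad
\|\theta^{(p)}u\|_{L^1}\le\sum_{J,Q}m(\ell+\sigma\ell)\le\|R\|_{L^1}+\frac\eta3 .
\]
At each time only one $J$ contributes to $\theta$. Therefore
\[
\theta^{(p)}\ge0,\qquad\sup_t\|\theta^{(p)}(t)\|_{L^1}\le\frac{\|R\|_{L^1}}{n\ell},\qquad\|\theta^{(c)}\|_{L^\infty}\le\frac{2|c|}{n\ell}.
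\]
Since $u\in L^1$ and $\min_{\mathcal K}\bar\rho>0$, properties (a)--(c) hold for large $n$. This proves Proposition \ref{p_inductive}. \qed

\section{Proof of Proposition \ref{p_dipole}}\label{s_dipole}

The dipole consists of two nearly circular patches of radius $r$ and vorticity $\pm\lambda$, at a distance of order $\delta$ from each other, where
\[
r=\eps\delta,\qquad\lambda=\frac{2\delta}{r^2}=\frac2{\eps^2\delta}.
\]
Fix an integer $k\ge1$ with $k(2/p-1)>2-2/p$. Except in the construction of Lemma \ref{l_approx}, we take $\delta=\eps^k$, so that
\begin{equation}\label{eq_small}
\lambda r^{2/p}=2\eps^{k(2/p-1)-(2-2/p)}\longrightarrow0 .
\end{equation}
All estimates are uniform in $t\in[t_0,t_1]$, and constants do not depend on $\eps$. A quantity is \emph{negligible}, written $\negl$, if it is $O(\eps^N)$ for every $N$. Fix $d_0\in(0,1/4)$ with $\dist(\bar X(t),\supp\bar\omega(t))\ge d_0$ for all $t$.

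\subsection{The approximate solution}

Identify $\R^2$ with $\mathbb C$. For a small smooth function $h(\phi)$ on the circle with zero mean, put
\[
S(h)=\{|y|^2<1+2h(\arg y)\},\qquad y_h(\phi)=\sqrt{1+2h(\phi)}\,e^{i\phi},\qquad n_h=-(\partial_\phi y_h)^\perp .
\]
The set $S(h)$ has area $\pi$, its boundary is parametrized by $y_h$, and $n_h\,d\phi$ is the outer normal times the length element. If $h$ depends on time, then $\partial_ty_h\cdot n_h=\partial_th$.

Our unknown is a tuple $Z=(\zeta^a,h_+,h_-,X,\xi)$ of smooth functions. We require $\zeta^a(t,x)$ and $h_\pm(t,\phi)$ to have zero mean at each time, and $\zeta^a$ to be supported in the space-time set $\Sigma=\supp\bar\omega$. Define
\begin{gather*}
X_-=X,\qquad X_+=X+\delta\xi,\qquad S_\pm=S(h_\pm),\qquad A^a_\pm=X_\pm+rS_\pm,\\
\sigma^a=r^{-2}(\one_{A^a_+}-\one_{A^a_-}),\qquad\omega^a=\zeta^a+2\delta\sigma^a,\qquad F=K*\zeta^a,\qquad u^a=F+2\delta K*\sigma^a .
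\end{gather*}
The failure of $\omega^a$ to be transported by $u^a$ is measured by
\[
\mathcal D_0=\partial_t\zeta^a+\diver(u^a\zeta^a),\qquad
\mathcal D_\pm=\partial_th_\pm-r^{-1}\big(u^a(X_\pm+ry_{h_\pm})-\dot X_\pm\big)\cdot n_{h_\pm}.
\]
All three have zero mean. For $|y|\le2$ we have
\begin{equation}\label{eq_ua}
u^a(X_\pm+ry)=\pm\frac2\eps(K_0*\one_{S_\pm})(y)+U_\pm(y),
\end{equation}
where
\begin{align*}
U_\pm(y)={}&F(X_\pm+ry)\mp2\int_{S_\mp}K_0\big(\pm\xi+\eps(y-y')\big)\,dy'\\
&+2\delta\sum_{j=\pm}j\int_{S_j}(K-K_0)\big(X_\pm-X_j+r(y-y')\big)\,dy' .
\end{align*}

\begin{lemma}\label{l_approx}
There is a family $Z(\eps,\delta)$, smooth near $(0,0)$ and equal at $(0,0)$ to $\bar Z=(\bar\omega,0,0,\bar X,\bar\xi)$, such that for $\delta=\eps^k$ the functions $\mathcal D_0,\mathcal D_\pm$ and all their derivatives are negligible.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the Fourier modes $e^{ij\phi}$ with $|j|\ge2$. Consider the system
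\begin{gather}
\mathcal D_0=0,\qquad\Pi(\lambda^{-1}\mathcal D_\pm)=0,\qquad\int_{S_\pm}y\,dy=0,\label{eq_sys1}\\
\dot X=\fint_{S_-}U_-,\qquad\dot\xi=\frac1\delta\Big(\fint_{S_+}F(X_++ry)\,dy-\fint_{S_-}F(X_-+ry)\,dy\Big),\label{eq_sys2}
\end{gather}
which we abbreviate as $\mathcal F(\eps,\delta,Z)=0$. The kernels are odd, so $K_0*\one_{S_\pm}$ has zero mean on $S_\pm$, and $K*\sigma^a$ has the same mean on $A^a_+$ as on $A^a_-$. Thus \eqref{eq_sys2} is equivalent to $\dot X_\pm=\fint_{A^a_\pm}u^a$.

We check that $\mathcal F$ is smooth across $\eps=0$ and $\delta=0$, jointly in all variables, when $Z$ ranges over a smooth finite-dimensional family near $\bar Z$. This is clear for $U_\pm$. It holds for $\mathcal D_0$ because the patches stay away from $\Sigma$. The bracket in \eqref{eq_sys2} is smooth and vanishes at $\delta=0$. Finally, \eqref{eq_ua} gives
\[
\lambda^{-1}\mathcal D_\pm=\frac{\eps^2\delta}2\partial_th_\pm\mp\mathcal N(h_\pm)-\frac\eps2\big(U_\pm(y_{h_\pm})-\dot X_\pm\big)\cdot n_{h_\pm},\qquad\mathcal N(h)=(K_0*\one_{S(h)})(y_h)\cdot n_h .
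\]
The term $\mathcal N$ is smooth because
\[
(K_0*\one_{S(h)})(y_h(\phi))=-\frac1{2\pi}\int_0^{2\pi}\log|y_h(\phi)-y_h(\phi-\phi')|\;\partial_\phi y_h(\phi-\phi')\,d\phi',
\]
and the logarithm differs from $\log|1-e^{i\phi'}|$ by a smooth function.

By the Euler equations and \eqref{eq_ode}, $\mathcal F(0,0,\bar Z)=0$. We claim that the linearization $\mathcal L$ in $Z$ at this point is onto. Its first component is
\[
\zeta\longmapsto\partial_t\zeta+\bar u\cdot\nabla\zeta+(K*\zeta)\cdot\nabla\bar\omega .
\]
For a smooth source with zero mean and support in $\Sigma$, the solution with zero initial datum has the same properties, since $\Sigma$ is a union of trajectories of $\bar u$.

Next, $\mathcal N(h)=-\partial_\phi[(\frac1{2\pi}\log|\cdot|*\one_{S(h)})(y_h)]$. The potential of the unit disc has radial derivative $1/2$ on the circle, and
\begin{equation}\label{eq_fourier}
-\frac1{2\pi}\int_0^{2\pi}\log|e^{i\phi}-e^{i\phi'}|\,e^{ij\phi'}d\phi'=\frac{e^{ij\phi}}{2|j|}\qquad(j\ne0).
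\end{equation}
Hence $\mathcal N'(0)$ is Kelvin's multiplier $-\frac{ij}2(1-1/|j|)$, which is invertible for $|j|\ge2$. The linearization of $\int_{S(h)}y\,dy$ is $\int he^{i\phi}d\phi$, which determines the modes $j=\pm1$. Once the other unknowns are found, the linearization of \eqref{eq_sys2} is a linear ODE for the increments of $(X,\xi)$. This proves the claim.

Adding to $Z(\eps,\delta)$ a homogeneous polynomial $Z_N$ of degree $N\ge1$ in $(\eps,\delta)$ changes $\mathcal F$ by $\mathcal LZ_N$ plus terms of order $N+1$. We can therefore solve the system in formal power series. Borel's lemma gives a smooth family with this Taylor series. For $\delta=\eps^k$, it satisfies \eqref{eq_sys1} and \eqref{eq_sys2} up to errors which are negligible with all derivatives.

It remains to control the modes $j=\pm1$ of $\mathcal D_\pm$. By the divergence theorem,
\[
\int_0^{2\pi}\mathcal D_\pm\,y_{h_\pm}\,d\phi=\frac d{dt}\int_{S_\pm}y\,dy-\frac\pi r\Big(\fint_{A^a_\pm}u^a-\dot X_\pm\Big).
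\]
The right side is negligible with its derivatives, and so is $\Pi\mathcal D_\pm$. Since $y_{h_\pm}=e^{i\phi}+O(\eps)$, this is a uniformly invertible linear system for the two remaining modes.
\end{proof}

From now on $Z$ is this family. In particular $Z-\bar Z=O(\eps)$ with all derivatives.

\subsection{A relative stream function}

On the discs $D_\pm=B_{2r}(X_\pm)$ we use the coordinates
\[
y=\frac{x-X_\pm}r,\qquad\phi=\arg y,\qquad s=\frac{|y|^2-1}2-h_\pm(t,\phi).
\]
Then $dy=ds\,d\phi$ and $A^a_\pm=\{s<0\}$. Let $L_\pm=\{|s|\le\eps\}\subset D_\pm$.

Fix a smooth function $\chi$ on $[0,2]$, equal to $0$ near $0$ and to $1$ on $[1/2,2]$. Let $q_\pm(t,\phi)$ be the zero-mean solution of $\partial_\phi q_\pm=-\partial_th_\pm$. Set
\[
W_\pm=\nabla_y^\perp\big(\chi(|y|)q_\pm\big),\qquad V=\dot X_\pm+rW_\pm(y)\quad\text{on }D_\pm .
\]
For $|y|\ge1/2$ we have $W_\pm=\partial_th_\pm\,y/|y|^2$, so $s$ and $\phi$ are constant along the trajectories of $V$ there. In particular
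\[
\diver V=0,\qquad\partial_t\sigma^a+\diver(V\sigma^a)=0 .
\]
Since $\dot X_+-\dot X_-=O(\delta)$, we also have
\begin{equation}\label{eq_Vlip}
|V(x)-V(x')|\le C|x-x'|\qquad\text{for all }x,x'\in D_+\cup D_- .
\end{equation}

\begin{lemma}\label{l_Psi}
On $D_+\cup D_-$ we can write
\begin{equation}\label{eq_split}
u^a=V+2\delta\nabla^\perp\Psi+f,
\end{equation}
where $f$ is negligible, and $\Psi$ is $C^1$ in $(t,x)$, vanishes on $\partial A^a_\pm$ and satisfies $|\nabla\Psi|\le C/r$. On $L_\pm$,
\begin{equation}\label{eq_Psi}
\Psi=\pm\big(\tfrac12+o(1)\big)s,\qquad|\partial_t\Psi+V\cdot\nabla\Psi|\le C|s| .
\end{equation}
\end{lemma}

\begin{proof}
Write $u^a-V=2\delta\nabla^\perp\Psi_0$ on $D_\pm$. Normalize $\Psi_0$ so that its trace $\beta(t,\phi)$ on $\partial A^a_\pm$ has zero mean. A direct computation gives $\partial_\phi\beta=\lambda^{-1}\mathcal D_\pm$. Put $\Psi=\Psi_0-\chi(|y|)\beta$ and $f=2\delta\nabla^\perp(\chi(|y|)\beta)$. Then $f$ is negligible with all derivatives, and \eqref{eq_ua} yields
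\[
\nabla_y^\perp\Psi=\pm K_0*\one_{S_\pm}+\frac\eps2(U_\pm-V-f).
\]
This is bounded, and on $L_\pm$ it equals $\pm y^\perp/2+o(1)$. Hence $\partial_s\Psi=|y|^{-2}y\cdot\nabla_y\Psi=\pm\frac12+o(1)$ on $L_\pm$.

The divergence-free field $W_\pm$ is uniformly Lipschitz and transports $S_\pm$. Along one of its trajectories $y(t)$,
\[
\frac d{dt}(K_0*\one_{S_\pm})(y(t))=\int_{S_\pm}\nabla K_0(y-y')\big(W_\pm(y)-W_\pm(y')\big)\,dy'=O(1).
\]
The other terms of $\nabla_y^\perp\Psi$ have bounded derivatives in $(t,y)$. Thus $\partial_t\partial_s\Psi$ is bounded in the coordinates $(t,s,\phi)$. Integration from $s=0$ gives \eqref{eq_Psi}.
\end{proof}

Since $\Psi$ vanishes on $\partial A^a_\pm$, we have $\int_{A^a_\pm}\nabla^\perp\Psi=0$. Also $\int(K*\sigma^a)\sigma^a=0$. Hence \eqref{eq_split} gives
\begin{equation}\label{eq_means}
\int_{A^a_\pm}(u^a-V-f)=0,\qquad\int(F-V-f)\,\sigma^a=0 .
\end{equation}

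\subsection{Definition of the errors}

Let $u=K*\omega$ be the Yudovich solution with $\omega(t_0)=\omega^a(t_0)$. Transporting the three parts of the datum by its flow, we write $\omega=\zeta+\lambda(\one_{A_+}-\one_{A_-})$. Let $a(t)$ be the barycentre of $A_-$ minus that of $A_-^a$. Define
\begin{gather*}
\tilde A_\pm=A_\pm-a,\qquad w_\pm=\pm r^{-2}(\one_{\tilde A_\pm}-\one_{A^a_\pm}),\qquad w=w_++w_-,\qquad\tilde\sigma=\sigma^a+w,\\
P=\frac1r\int x\,w\,dx,\qquad E=K*(\zeta-\zeta^a),\qquad\alpha=\frac{|a|+\|E\|_{L^2}}\eps .
\end{gather*}
Then $\int w_\pm=0$ and $\int xw_-=0$. The sets $\tilde A_\pm$ are transported by
\begin{equation}\label{eq_utilde}
\tilde u=u(\cdot+a)-\dot a=u^a+2\delta K*w+g,\qquad g=F(\cdot+a)-F+E(\cdot+a)-\dot a .
\end{equation}
We work on the largest interval $[t_0,t_*]\subset[t_0,t_1]$ on which
\begin{equation}\label{eq_boot}
|a|\le\eps,\qquad\dist(\bar X,\supp\zeta)\ge d_0/2,\qquad\partial\tilde A_\pm\subset L_\pm .
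\end{equation}
The function $\one_{\tilde A_\pm}$ is then constant on each of the two components of $\T^2\setminus L_\pm$. Since $|\tilde A_\pm|=\pi r^2$, it follows that $w_\pm$ is supported in $L_\pm$.

The field $E$ is harmonic in $B_{d_0/2}(\bar X)$, so $|E|+|\nabla E|\le C\|E\|_{L^2}$ in $B_{d_0/4}(\bar X)$. Thus $|\nabla g|\le C\eps\alpha$ near the dipole. With $b=g(X)$ we obtain
\begin{equation}\label{eq_g}
|g-b|\le Cr\alpha\qquad\text{on }D_+\cup D_- .
\end{equation}

\subsection{Estimates on $a$, $P$ and $E$}

Differentiating $\int xw_-=0$ gives $\int_{\tilde A_-}\tilde u=\int_{A^a_-}V$. The velocity induced by a patch has zero mean on that patch. Using \eqref{eq_means}, we get
\[
\fint_{\tilde A_-}g=\fint_{A^a_-}F-\fint_{\tilde A_-}F+2\pi\delta\Big(\fint_{A^a_-}\fint_{A^a_+}-\fint_{\tilde A_-}\fint_{\tilde A_+}\Big)K(x-x')\,dx'dx+\negl .
\]
The oscillation of $F$ on $D_-$ is $O(r)$, and that of $\delta K(x-x')$ on $D_-\times D_+$ is $O(\eps)$. By \eqref{eq_g} and the definition of $g$,
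\begin{equation}\label{eq_a}
|b|+|\dot a|\le C\eps(\|w\|_{L^1}+\alpha)+\negl .
\end{equation}

Next, $r\dot P=\int\tilde u\tilde\sigma-\int V\sigma^a$. Using $\int(K*\tilde\sigma)\tilde\sigma=0$, $\int\tilde\sigma=0$ and \eqref{eq_means}, we find
\[
r\dot P=\int Fw+\int(g-b)\tilde\sigma+\int f\sigma^a .
\]
Since $\int w_\pm=0$, the first integral is $O(r\|w\|_{L^1})$. Therefore
\begin{equation}\label{eq_P}
|\dot P|\le C(\|w\|_{L^1}+\alpha)+\negl .
\end{equation}

Finally, we test the equation
\[
\partial_t(\zeta-\zeta^a)+\diver\big(u^a(\zeta-\zeta^a)+(u-u^a)\zeta\big)=-\mathcal D_0
\]
with $\psi=G*(\zeta-\zeta^a)$. Outside $B_{d_0/2}(\bar X)$, the field $u^a$ agrees with a field $\hat u$ which is uniformly Lipschitz on $\T^2$. Integration by parts gives $|\int\hat u\cdot\nabla\psi\,\Delta\psi|\le C\|E\|_{L^2}^2$. On $\supp\zeta$ we have $u-u^a=E+O(\delta\|w\|_{L^1}+\delta|a|)$. Moreover $E\cdot\nabla\psi=0$ and $|\zeta|\le C$. As $\delta\le\eps$, we conclude that
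\begin{equation}\label{eq_E}
\frac d{dt}\frac{\|E\|_{L^2}^2}{\eps^2}\le C(\|w\|^2_{L^1}+\alpha^2)+\negl .
\end{equation}

\subsection{Estimate on the relative energy}

Define
\[
Q=\int|s||w|\,dx,\qquad H=\int\Psi w\,dx+\frac12\int(G*w)\,w\,dx .
\]

\begin{lemma}\label{l_coercive}
For small $\eps$ we have $\|w\|_{L^1}^2\le CQ$ and $H\ge Q/5-C_0|P|^2$.
\end{lemma}

\begin{proof}
Consider one of the two patches. Let $\hat w$ be $r^2w_\pm$ as a function of $y$, and let $Q_\pm$ be its contribution to $Q$. Put $\kappa(\phi)=\int|\hat w|\,ds$ and $m(\phi)=\int\hat w\,ds$. The function $\pm\hat w$ takes values in $\{0,1\}$ for $s>0$ and in $\{-1,0\}$ for $s<0$. If $\kappa_1$ and $\kappa_2$ are the contributions of these two sides to $\kappa$, then
\[
\int|s||\hat w|\,ds\ge\frac{\kappa_1^2+\kappa_2^2}2\ge\max\Big\{\frac{\kappa^2}4,\frac{m^2}2\Big\}.
\]
Thus $\|\kappa\|_{L^2}^2\le4Q_\pm$ and $\|m\|_{L^2}^2\le2Q_\pm$. The first assertion follows. By \eqref{eq_Psi} and the sign of $w$, we also have $\int\Psi w=(\frac12+o(1))Q$.

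For a compactly supported measure $\mu$ on $\R^2$ with zero mass, write
\[
\|\mu\|_*^2=-\frac1{2\pi}\iint\log|y-y'|\,d\mu\,d\mu
\]
for its squared $\dot H^{-1}$ norm. Let $\mu$ be the measure $m\,d\phi$ on the unit circle. Integrating along rays, we write $\hat w-\mu$ as the divergence of a radial field bounded by $C\kappa(\phi)$ and supported in an annulus of width $C\eps$. Hence $\|\hat w-\mu\|_*^2\le C\eps Q$.

The first moment of $\hat w$ is $P$ or $0$, so $|\int me^{i\phi}d\phi|\le|P|+C\eps\|w\|_{L^1}$. By \eqref{eq_fourier},
\[
\|\mu\|_*^2\le Q\qquad\text{and}\qquad\|\mu\|_*^2\le\tfrac14\|m\|_{L^2}^2+C|P|^2+o(1)Q .
\]
It follows that $\|\hat w\|_*^2\le\frac12Q_\pm+C|P|^2+o(1)Q$.

The interaction between the two patches and the smooth part of $G$ contribute $O(\eps)\|w\|^2_{L^1}$ to $H$. Indeed the relevant kernels oscillate by $O(\eps)$, and $\int w_\pm=0$. Altogether $H\ge(\frac12-\frac14-o(1))Q-C|P|^2$.
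\end{proof}

\begin{lemma}\label{l_dH}
We have $\dot H\le C(Q+\alpha^2)+\negl$.
\end{lemma}

\begin{proof}
Put $\tilde\Psi=\Psi+G*w$. By \eqref{eq_split} and \eqref{eq_utilde},
\[
\partial_tw+\diver\big(Vw+(2\delta\nabla^\perp\tilde\Psi+f+g)\tilde\sigma\big)=0 .
\]
When we test this with $\tilde\Psi$, the large term $\nabla^\perp\tilde\Psi$ drops out exactly. We are left with
\[
\dot H=\int(\partial_t\Psi+V\cdot\nabla\Psi)w+\int V\cdot\nabla(G*w)\,w+\int(f+g)\cdot\nabla\tilde\Psi\,\tilde\sigma .
\]
The first integral is at most $CQ$ by \eqref{eq_Psi}. The second equals
\[
\frac12\iint(V(x)-V(x'))\cdot\nabla G(x-x')\,w(x)w(x')\,dx\,dx',
\]
which is at most $C\|w\|_{L^1}^2$ by \eqref{eq_Vlip}. The contribution of $f$ to the third is negligible. We split $g=(g-b)+b$.

The field $g-b$ is divergence-free and $\Psi=0$ on $\partial A^a_\pm$, so $\int(g-b)\cdot\nabla\Psi\,\sigma^a=0$. We have $|\nabla\Psi|\le C/r$ and $|\nabla G|*|\tilde\sigma|\le C/r$. Hence \eqref{eq_g} gives
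\[
\int(g-b)\cdot\nabla\tilde\Psi\,\tilde\sigma=\int(g-b)\cdot\big(w\nabla\Psi+\tilde\sigma\nabla G*w\big)\le C\alpha\|w\|_{L^1}.
\]
For the constant $b$ we use $2\delta\nabla^\perp\tilde\Psi=2\delta K*\tilde\sigma+F-V-f$ and \eqref{eq_means} to get
\[
2\delta\int\nabla^\perp\tilde\Psi\,\tilde\sigma=\int(F-V-f)\,w=O(r\|w\|_{L^1})+\negl .
\]
The contribution of $b$ is thus at most $C\eps|b|\|w\|_{L^1}+\negl$. We conclude by \eqref{eq_a} and Lemma \ref{l_coercive}.
\end{proof}

\subsection{Conclusion}

By Lemma \ref{l_coercive}, the functional
\[
\mathcal H=H+(C_0+1)|P|^2+\eps^{-2}\big(|a|^2+\|E\|_{L^2}^2\big)
\]
is bounded below by a positive multiple of $Q+|P|^2+\alpha^2$. It vanishes at $t_0$. By \eqref{eq_a}, \eqref{eq_P}, \eqref{eq_E} and Lemma \ref{l_dH}, it satisfies $\dot{\mathcal H}\le C\mathcal H+\negl$. Hence $\|w\|_{L^1}$ and $\alpha$ are negligible on $[t_0,t_*]$. So are $g$ on $D_\pm$ and $\|K*w\|_{L^\infty}\le C\|w\|_{L^1}^{1/2}\|w\|_{L^\infty}^{1/2}$.

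We now improve the three conditions in \eqref{eq_boot}. The first is improved because $a$ is negligible. For the second, $E$ is bounded in $W^{1,4}$ and tends to $0$ in $L^2$, hence uniformly. So $u\to\bar u$ uniformly outside $B_{d_0/2}(\bar X)$. By Gr\"onwall's lemma, $\supp\zeta(t)$ stays within $o(1)$ of $\supp\bar\omega(t)$.

For the third, $\tilde u=V+2\delta\nabla^\perp\Psi+\negl$ on $D_\pm$. Along a trajectory of $\tilde u$ starting on $\partial A^a_\pm(t_0)$, estimate \eqref{eq_Psi} gives $|\frac d{dt}\Psi|\le C|\Psi|+\negl$. Thus $s$ is negligible on $\partial\tilde A_\pm$. By continuity, $t_*=t_1$ for small $\eps$.

Take $u^\eps=u$, $r_\eps=r$, and let
\[
Y^\eps=X+\delta\Big(\frac12\xi+\frac{\sqrt3}2\xi^\perp\Big)
\]
be the third vertex of an equilateral triangle with vertices $X_\pm$. Then $Y^\eps\to\bar X$ in $C^1$. Since $A_\pm\subset B_{3r}(X_\pm)$, on $B_r(Y^\eps)$ we have
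\[
u^\eps=\bar u(t,\bar X)+2\pi\delta\big(K_0(Y^\eps-X_+)-K_0(Y^\eps-X_-)\big)+o(1)=\bar u(t,\bar X)-\frac{\xi^\perp}{|\xi|^2}+o(1).
\]
By \eqref{eq_ode}, this is $\dot Y^\eps+o(1)$. Finally, $\|\omega^\eps(t_0)-\bar\omega(t_0)\|_{L^p}\le C\eps+C\lambda r^{2/p}$, which tends to $0$ by \eqref{eq_small}. \qed

\section{Proof of the non-uniqueness results}

\subsection{Proof of Theorem \ref{t_density}}

Let $\mathcal G_0$ be the set of Lemma \ref{l_generic}. Fix $(J,x_0,z,\eta)$ with $z\ne0$, and let $\mathcal O$ be the set of $\omega_0\in\mathcal G_0$ whose solution has a $(J,x_0,z,\eta)$-carrier. By continuity of the solution map, $\mathcal O$ is relatively open in $\mathcal G_0$. We show that it is dense.

Let $\omega^*$ be a smooth solution, and fix $t_0\in J$ and $\sigma>0$. Choose a smooth solution $\bar\omega$ such that $\|\bar\omega(t_0)-\omega^*(t_0)\|_{L^p}<\sigma$ and $\bar\omega(t_0)$ vanishes near the segment $[x_0,x_0+z]$. For small $\tau>0$, solve \eqref{eq_ode} on $[t_0,t_0+\tau]\subset J$ with
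\[
\bar X(t_0)=x_0,\qquad\bar\xi(t_0)=\tau z^\perp/|z|^2 .
\]
Then $|\bar\xi(t)-\bar\xi(t_0)|\le C\tau^2$, and hence $|\frac d{dt}\bar X-z/\tau|\le C$, with $C$ independent of $\tau$. Fix $\tau$ so small that $C\tau<\eta/2$ and $\bar X(t)\notin\supp\bar\omega(t)$ on this interval.

For small $\eps$, the solution given by Proposition \ref{p_dipole} has a $(J,x_0,z,\eta)$-carrier and satisfies $\|\omega^\eps(t_0)-\omega^*(t_0)\|_{L^p}<\sigma$. Now mollify $\omega^\eps(t_0)$. The resulting smooth solutions have uniformly bounded vorticities. By compactness and Yudovich's uniqueness theorem, their velocities converge to $u^\eps$ in $C([t_0,t_0+\tau];L^2)$. So some smooth solution, defined on $[0,1]$, has the same two properties. Its datum at time $0$ belongs to $\mathcal O$, and by \eqref{eq_Lpstab} it lies within $C(\omega^*)\sigma$ of $\omega^*(0)$. Thus $\mathcal O$ is dense.

Let $\mathcal G$ be the intersection of the sets $\mathcal O$ over all rational data. By Baire's theorem, it is a dense $G_\delta$ subset of $L^p_0$. For $\omega_0\in\mathcal G$, the solution $u$ satisfies (U) and has all carriers.

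Now let $\bar\rho$, $\bar b$ and $\eta\le1$ be as in the statement. The pair $\rho_0=\bar\rho$, $R_0=\bar\rho(\bar b-u)$ solves \eqref{eq_defect}. Given $(\rho_q,R_q)$, apply Proposition \ref{p_inductive} to $R_q$ with tolerance $2^{-q-1}\eta$. Call its output $(\theta_{q+1},R_{q+1})$ and put $\rho_{q+1}=\rho_q+\theta_{q+1}$. The new pair again solves \eqref{eq_defect}.

By (a), $\rho_q$ converges in $C([0,1];L^1)$ to a function $\rho$ satisfying (ii), and $\sum_q\|R_q\|_{L^1}<\infty$. By (b), $\rho_qu$ converges in $L^1$, necessarily to $\rho u$. Hence $\rho$ solves \eqref{eq_continuity}. By (c), $\rho\ge(1-\eta)\bar\rho\ge0$. Properties (i) and (iii) hold because every $\theta_q$ is supported in $\mathcal U$. \qed

\subsection{Proof of Theorem \ref{t_main}}

Only (NU) remains. We use the superposition principle \cite[Theorem 3.2]{A} in the following form. Let $\rho\in C([0,1];L^1)$ be a nonnegative solution of the continuity equation for a Borel field $v$, with $\rho v\in L^1$. Then there is a measure on paths, concentrated on integral curves of $v$, whose marginal at each time $t$ is $\rho(t)\mathscr L^2$.

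Fix a smooth path $\bar\gamma$ and an integer $n\ge3$. Let $\varphi\ge0$ be smooth and positive exactly on $B_{1/n}$. Apply Theorem \ref{t_density} with $\bar\rho(t,x)=\varphi(x-\bar\gamma(t))$ and $\bar b=\bar\gamma'(t)$. The resulting $\rho$ is a function, so it also solves the continuity equation for any Borel representative $v$ of $u$.

By (iii), almost every curve of the associated measure satisfies $|\gamma(t)-\bar\gamma(t)|\le1/n$ at all rational times, hence at all times. By (i), its initial marginal has a positive density on $B_{1/n}(\bar\gamma(0))$. Disintegrating with respect to $\gamma(0)$, we see that a.e.\ point of this ball is the starting point of an integral curve of $v$ within $1/n$ of $\bar\gamma$. We conclude by letting $n$ vary and letting $\bar\gamma$ range over a countable dense set of paths. \qed

\section{The case $p=2$}

Here we prove Theorem \ref{t_two}. Since $\nabla u$ and $\omega$ both lie in $L^\infty_tL^2_x$, the uniqueness theorem of \cite{DL} applies to the vorticity equation. Thus $\omega\in C([0,1];L^2)$ is transported by the regular Lagrangian flow $\XX$, and $|\omega|^{4/3}$ solves \eqref{eq_continuity}.

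Let $M$ be the maximal operator in space. Its weak $(1,1)$ bound gives $\|(Mf)^{1/2}\|_{L^1(\T^2)}\le C\|f\|_{L^1}^{1/2}$. Since $\XX$ preserves area, for a.e.\ $x$ the path $X=\XX(\cdot,x)$ is an integral curve of $v$ and
\[
\Gamma(t):=\big(M|\nabla u|^2\big)^{1/2}(t,X(t))\in L^1(0,1),\qquad M|\omega(0)|^{4/3}(x)<\infty .
\]
We fix such an $x$ and show that $X$ is the only integral curve starting there. For $r>0$ put
\[
\omega_r(t,y)=\omega(t,X(t)+ry),\qquad u_r(t,y)=\frac{v(t,X(t)+ry)-v(t,X(t))}r .
\]
Then $|\omega_r|^{4/3}$ solves the continuity equation for $u_r$. We write $If(y)=\int f(y')|y-y'|^{-1}dy'$.

\subsection{Estimates around a regular trajectory}

\begin{lemma}\label{l_local}
If $\Gamma(t)<\infty$, then for every $r>0$, every $y\in B_4$ and every Borel set $A\subset B_8$,
\begin{gather}
|u_r(y)|\le C\Gamma+I(|\omega_r|\one_{B_8})(y),\label{eq_point}\\
\int_AI(|\omega_r|\one_A)\,|\omega_r|^{4/3}\le C\Gamma\int_A|\omega_r|^{4/3}.\label{eq_cluster}
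\end{gather}
Moreover, there is $L\in[1,\infty)$ such that $\int_{B_8}|\omega_r(t)|^{4/3}\le L$ for all $t$ and $r$.
\end{lemma}

\begin{proof}
By the definition of $\Gamma$, both $\|\nabla u_r\|_{L^2(B_8)}$ and $I(|\omega_r|\one_{B_8})(0)$ are at most $C\Gamma$. At the points of $B_8$ where $I(|\omega_r|\one_{B_8})$ is finite, the Biot--Savart integral converges absolutely. There we have $u_r=K_0*(\omega_r\one_{B_8})+h$, for a field $h$ which is continuous in $B_8$. This field has zero curl and divergence, so it is harmonic. Since $\|\nabla h\|_{L^2(B_8)}\le C\Gamma$, we get $|\nabla h|\le C\Gamma$ in $B_4$. Together with $u_r(0)=0$, this proves \eqref{eq_point}.

The Hardy--Littlewood--Sobolev inequality gives $\|If\|_{L^4}\le C\|f\|_{L^{4/3}}$. For $f=|\omega_r|\one_A$, H\"older's inequality then yields
\[
\int(If)f^{4/3}\le\|If\|_{L^4}\|f^{1/3}\|_{L^4}\|f\|_{L^2}\le C\|f\|_{L^2}\int f^{4/3},
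\]
which implies \eqref{eq_cluster}.

Let $\chi$ be smooth with $\one_{B_1}\le\chi\le\one_{B_2}$, and put $m_r(t)=\int\chi|\omega_r|^{4/3}$. By the continuity equation, \eqref{eq_point} and \eqref{eq_cluster},
\[
|\dot m_r|\le C\int_{B_2}|u_r||\omega_r|^{4/3}\le C\Gamma\int_{B_8}|\omega_r|^{4/3}\le C\Gamma m_{8r}.
\]
For $r_0>0$ the function $\sup_{r\ge r_0}m_r(t)$ is bounded. By Gr\"onwall's lemma it is at most
\[
C\exp\big(C\|\Gamma\|_{L^1}\big)\,M|\omega(0)|^{4/3}(x),
\]
which does not depend on $r_0$.
\end{proof}

\subsection{Convex envelopes}

Let $f\in C^1([1/2,3])$ satisfy $f'\le1$ and $|f(s)-s|\le1/100$. Let $U$ be a primitive of $f$, and let $\Lambda_f$ be the derivative, in $(1/2,3)$, of the convex envelope of $U$. A \emph{contact point} of $f$ is a point where $U$ equals its envelope.

The contact set is closed, and limits of contact points under uniform convergence of $f$ are contact points. At interior contact points $\Lambda_f=f$, and on each component of the complement $\Lambda_f$ is constant. It follows that $\Lambda_f$ is nondecreasing and $1$-Lipschitz.

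Let $\tilde f$ be another such function, and let $s\in(1/2,3)$. Let $a$ be the largest contact point of $\tilde f$ with $a\le s$, and $b$ the smallest contact point of $f$ with $b\ge s$. The tangent lines to the two envelopes at $s$ lie below the respective primitives, and touch them at $a$ and at $b$. Hence $\int_a^b\tilde f\ge(b-a)\Lambda_{\tilde f}(s)$ and $\int_a^bf\le(b-a)\Lambda_f(s)$, so that
\begin{equation}\label{eq_env}
\Lambda_{\tilde f}(s)-\Lambda_f(s)\le\fint_a^b(\tilde f-f).
\end{equation}
If $a=b$, we read the average as the value at $a$, and \eqref{eq_env} is an equality.

In particular $\|\Lambda_{\tilde f}-\Lambda_f\|_{L^\infty}\le\|\tilde f-f\|_{L^\infty}$. Comparison with the identity gives $|\Lambda_f(s)-s|\le1/100$. Consequently the components of the non-contact set have length at most $1/50$.

\subsection{The cost of crossing an annulus}

From now on constants may depend on $L$, but not on $r$.

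\begin{prop}\label{p_cross}
Let $y$ be an absolutely continuous solution of $\dot y=u_r(t,y)$ on $[t_0,t_1]$, with $|y(t_0)|=1\le|y(t)|\le2=|y(t_1)|$. Then $1\le C\int_{t_0}^{t_1}(1+\Gamma)\,dt$.
\end{prop}

\begin{proof}
Let $\mu_t=(100L)^{-1}|\omega_r(t)|^{4/3}\one_{B_8}\mathscr L^2$, a measure of mass at most $1/100$. Let $\varphi_\eta$ be a standard mollifier on $\R$ supported in $[-\eta,\eta]$, where $\eta<1/100$, and let $\Phi_\eta(s)=\int_{-\infty}^s\varphi_\eta$. For $s\in[1/2,3]$ define
\[
f_t(s)=s-\int\Phi_\eta(s-|y|)\,d\mu_t(y),\qquad j_t(s)=\int\varphi_\eta(s-|y|)\,u_r(t,y)\cdot\frac y{|y|}\,d\mu_t(y).
\]
Each $f_t$ is of the type considered above. By the continuity equation, $t\mapsto f_t$ is absolutely continuous with values in $C([1/2,3])$, and its derivative is $j_t$ for a.e.\ $t$.

\smallskip
\emph{Step 1: there is little vorticity near a contact point.} Let $c\in[0.9,2.1]$ be a contact point of $f_t$. For $\ell\le0.4$ we have $U(c+\ell)+U(c-\ell)-2U(c)\ge0$, which means that
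\[
\int(\ell-|s-c|)_+\int\varphi_\eta(s-|y|)\,d\mu_t(y)\,ds\le\ell^2 .
\]
We apply this with $4\ell$ in place of $\ell$ if $\eta\le\ell\le0.1$, and use the bound on the total mass if $\ell>0.1$. This gives
\begin{equation}\label{eq_good}
\mu_t\big(\{\,||y|-c|\le\ell\,\}\big)\le8\ell\qquad\text{for all }\ell\ge\eta .
\end{equation}
Such bounds control the velocity. Suppose that $A\subset B_8$ and $\mu_t(A\cap B_\ell(y))\le32\ell$ for all $\ell>0$, where $y\in B_4$. H\"older's inequality gives $\int_{A\cap B_\ell(y)}|\omega_r|\le C\ell^{5/4}$. Summing over dyadic $\ell\le16$, we get
\begin{equation}\label{eq_pot}
I(|\omega_r|\one_A)(y)\le C .
\end{equation}

\smallskip
\emph{Step 2: the flux between two contact points.} Let $a\le b$ be contact points of $f_t$ in $[0.9,2.1]$. We claim that
\begin{equation}\label{eq_flux}
\Big|\fint_a^bj_t\Big|\le C(1+\Gamma(t)).
\end{equation}
For $i=1,2$ let $A_i=\{a-i\eta\le|y|\le b+i\eta\}$. By \eqref{eq_good}, $\mu_t(A_2)\le8(b-a+2\eta)$. If $y\in A_1$, the set $B_\ell(y)\setminus A_2$ is empty for $\ell<\eta$. For $\ell\ge\eta$ it has mass at most $32\ell$, by \eqref{eq_good} at $a$ and at $b$. Hence \eqref{eq_pot} holds on $A_1$ with $A=B_8\setminus A_2$. By \eqref{eq_point}, and by \eqref{eq_cluster} applied to $A_2$,
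\[
\int_{A_1}|u_r|\,d\mu_t\le C(1+\Gamma)\,\mu_t(A_2)\le C(1+\Gamma)(b-a+\eta).
\]
The function $y\mapsto\fint_a^b\varphi_\eta(s-|y|)\,ds$ is supported in $A_1$ and bounded by $C/(b-a+\eta)$. This proves \eqref{eq_flux}.

\smallskip
\emph{Step 3: a slowly varying coordinate.} Put $s(t)=|y(t)|$ and $\Lambda(t)=\Lambda_{f_t}(s(t))$. This function is absolutely continuous, and $\Lambda(t_1)-\Lambda(t_0)\ge0.98$. Fix a time $t$ at which $\Gamma$ is finite, $\Lambda$ and $s$ are differentiable, and $\partial_tf_t=j_t$. For $h>0$, inequality \eqref{eq_env} gives
\[
\Lambda_{f_{t+h}}(s(t+h))-\Lambda_{f_t}(s(t+h))\le h\fint_{a_h}^{b_h}j_t+o(h),
\]
where $a_h\le b_h$ are contact points of $f_{t+h}$ and $f_t$ respectively, within $1/50$ of $s(t+h)$. As $h\to0$, every limit point of $(a_h,b_h)$ is a pair to which \eqref{eq_flux} applies.

The remaining increment $\Lambda_{f_t}(s(t+h))-\Lambda_{f_t}(s(t))$ is at most $|s(t+h)-s(t)|$. It vanishes for small $h$ unless $s(t)$ is a contact point of $f_t$. Let $T_\eta$ be the closed set of times at which it is one. We have shown that $\dot\Lambda\le C(1+\Gamma)+|\dot s|\one_{T_\eta}$ almost everywhere. Thus
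\begin{equation}\label{eq_last}
0.98\le\int_{t_0}^{t_1}\big(C(1+\Gamma)+|\dot s|\one_{T_\eta}\big)\,dt,
\end{equation}
with $C$ independent of $\eta$.

Let $\eta\to0$ along a sequence. If $t$ belongs to infinitely many $T_\eta$, then \eqref{eq_good} holds at $c=s(t)$ for every $\ell>0$. For a.e.\ such $t$, estimates \eqref{eq_pot} and \eqref{eq_point} give $|\dot s(t)|\le|u_r(t,y(t))|\le C(1+\Gamma(t))$. Hence $\limsup_\eta|\dot s|\one_{T_\eta}\le C(1+\Gamma)$ almost everywhere. Since $\dot s\in L^1$, the reverse Fatou lemma applied to \eqref{eq_last} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t_two}}

Suppose that $\gamma\ne X$ is an integral curve of $v$ starting at $x$, and lift both curves from the same point. For each sufficiently small dyadic $r$, let $t_1(r)$ be the first time at which $|\gamma-X|=2r$. Let $t_0(r)$ be the last earlier time at which $|\gamma-X|=r$. The intervals $[t_0(r),t_1(r)]$ do not overlap, and on each of them Proposition \ref{p_cross} applies to $y=(\gamma-X)/r$. Summing over $r$ gives $\int_0^1(1+\Gamma)\,dt=\infty$, a contradiction. \qed

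\begin{thebibliography}{DDMW20}

\bibitem[Amb08]{A} L. Ambrosio, \emph{Transport equation and Cauchy problem for non-smooth vector fields}, Lecture Notes in Math. 1927, Springer, 2008, 1--41.

\bibitem[BCDL21]{BCD} E. Bru\`e, M. Colombo and C. De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem[BCK24a]{BCK1} E. Bru\`e, M. Colombo and A. Kumar, \emph{Sharp nonuniqueness in the transport equation with Sobolev velocity field}, arXiv:2405.01670.

\bibitem[BCK24b]{BCK2} E. Bru\`e, M. Colombo and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, preprint, 2024.

\bibitem[CC21]{CC} L. Caravenna and G. Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, Comm. Partial Differential Equations 46 (2021).

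\bibitem[CS26]{CS} R. Colombo and M. Sorella, \emph{On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields}, arXiv:2612.02149.

\bibitem[CDL08]{CDL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem[DDMW20]{DDMW} J. D\'avila, M. del Pino, M. Musso and J. Wei, \emph{Gluing methods for vortex dynamics in Euler flows}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem[DL89]{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem[DG24]{DG} M. Dolce and Th. Gallay, \emph{The long way of a viscous vortex dipole}, preprint, 2024.

\bibitem[Gal24]{G} L. Galeati, \emph{Almost-everywhere uniqueness of Lagrangian trajectories for 3D Navier--Stokes revisited}, arXiv:2406.12788.

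\bibitem[Huy26]{H} L. Huysmans, \emph{The sharp well-posedness threshold for transport and applications to fluid equations}, arXiv:2612.05928.

\bibitem[Kum24]{Ku} A. Kumar, \emph{Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem[Lio96]{L} P.-L. Lions, \emph{Mathematical topics in fluid mechanics. Vol. 1: Incompressible models}, Oxford University Press, 1996.

\bibitem[LRZ25]{LRZ} H. L\"u, M. R\"ockner and X. Zhu, \emph{Non-uniqueness of (stochastic) Lagrangian trajectories for Euler equations}, preprint, 2025.

\bibitem[MS20]{MSa} S. Modena and G. Sattig, \emph{Convex integration solutions to the transport equation with full dimensional concentration}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 37 (2020).

\bibitem[MS18]{MSz} S. Modena and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE 4 (2018).

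\bibitem[PS23]{PS} J. Pitcho and M. Sorella, \emph{Almost everywhere nonuniqueness of integral curves for divergence-free Sobolev vector fields}, SIAM J. Math. Anal. 55 (2023); arXiv:2108.03194.

\bibitem[RS09]{RS} J. C. Robinson and W. Sadowski, \emph{Almost-everywhere uniqueness of Lagrangian trajectories for suitable weak solutions of the three-dimensional Navier--Stokes equations}, Nonlinearity 22 (2009).

\bibitem[Tan87]{T} Y. Tang, \emph{Nonlinear stability of vortex patches}, Trans. Amer. Math. Soc. 304 (1987).

\bibitem[WP85]{WP} Y. H. Wan and M. Pulvirenti, \emph{Nonlinear stability of circular vortex patches}, Comm. Math. Phys. 99 (1985), 435--450.

\bibitem[Yud63]{Y} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
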